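# Kernels with $k^{3/2+o(1)}$ Vertices for Feedback Vertex Set and Cliques or Trees Vertex Deletion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feedback Vertex Set asks whether deleting at most $k$ vertices turns a given graph into a forest. Thomassé (TALG, 2010) gave a kernel with $O(k^2)$ vertices, and subquadratic bounds appeared only very recently. We give a deterministic kernel with $k^{3/2+o(1)}$ vertices. We prove the same bound for Cliques or Trees Vertex Deletion, improving the $O(k^2)$ bound of Kumabe (2025).

Both kernels encode the verification of a solution in a small dense graph. The main step certifies, with $n^{3/2+o(1)}$ vertices, which members of a set system of total size $n^2$ meet a chosen set at least twice. It uses Ruzsa–Szemerédi graphs, which are familiar in kernelization as a tool for lower bounds.

## 1 Introduction

How many vertices does it take to ask whether a graph is $k$ deletions away from a forest? This is one of the basic questions of kernelization, where a polynomial-time algorithm must replace an instance by an equivalent one of size bounded in terms of $k$.

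> **Feedback Vertex Set:** Given an undirected graph $G$ and an integer $k$, is there a set $X$ of at most $k$ vertices such that $G-X$ is a forest?

The number of vertices in a kernel for this problem went from $O(k^{11})$ [6] to $O(k^3)$ [5] and then to $O(k^2)$ [20, 13]. The quadratic bound became the benchmark for related problems, including the following one.

> **Cliques or Trees Vertex Deletion:** Given an undirected graph $G$ and an integer $k$, is there a set $X$ of at most $k$ vertices such that every component of $G-X$ is a clique or a tree?

After kernels with $O(k^5)$ vertices [14] and $O(k^4)$ vertices [21], Kumabe [16] reached $O(k^2)$, matching Thomassé's bound. Cluster Vertex Deletion, which allows only cliques, has a kernel with $O(k)$ vertices [3]. Further progress therefore depends on the trees.

Kernels with $O(k^{2-\varepsilon})$ *edges* for Feedback Vertex Set would imply $\mathsf{NP}\subseteq\mathsf{coNP/poly}$ [8]. This leaves room for dense kernels with far fewer vertices, and a preprint of December 2026 [22] gives kernels with subquadratically many. Our main result brings the exponent down to $3/2$.

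**Theorem 1.** *Feedback Vertex Set admits a deterministic kernel with $k^{3/2+o(1)}$ vertices. The output is a simple graph.*

The method also handles clique components.

**Theorem 2.** *Cliques or Trees Vertex Deletion admits a deterministic kernel with $k^{3/2+o(1)}$ vertices.*

In both theorems the factor $k^{o(1)}$ is $2^{O(\sqrt{\log k}\,\log\log k)}$. The outputs are not subgraphs of the inputs. They may have parameter $k^{3/2+o(1)}$ and up to $k^{3+o(1)}$ edges. As in [16], the output of Theorem 2 may contain double edges. Whether $k^{1+o(1)}$ vertices suffice remains open.

### 1.1 Related Work

The closest work is [22]. Besides its upper bounds, it excludes deterministic kernels with $o(k\sqrt{\log k})$ vertices unless $\mathsf{NP}\subseteq\mathsf{coNP/poly}$, and it proves a quadratic lower bound for region replacement. Only part of its abstract was available to us, so we do not quote its vertex exponent or compare the constructions. We know of no earlier bound as small as that of Theorem 1.

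Sheng and Xiao [18] obtained kernels with few elements for $d$-Hitting Set. They encode a solution in a formula with few variables, let the formula choose among hash functions, and reduce the formula back to the problem. We follow this general plan. For us, however, all but few of the clauses must have width two, because they become edges.

Several ingredients are classical. We use expanders to schedule table accesses, as in batch codes [12], hashing modulo primes [9], and heavy paths [19]. The induced matchings in Lemma 12 are those of Ruzsa and Szemerédi [17], built from Behrend sets [2]. Related packings have been used to share communication channels [4] and to prove kernel lower bounds [8].

### 1.2 Technical Overview

An Independent Set instance with about $N$ vertices can simulate a nondeterministic computation of length $N$. Its edges can also check that a chosen submatrix of a fixed $N\times N$ matrix is zero. We use such *rectangle tests* to verify a solution of a quadratic kernel without reading the whole kernel.

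Let $S$ be an approximate solution, and let $R\subseteq S$ be the part that the guessed solution keeps. Only about $k$ of the subtrees of $G-S$ that we consider have two edges to $R$. The difficulty is to certify that a guessed list of them is complete. Abstractly, we have a set system of total size $n^2$ on $n\approx k$ elements, and a list of $n$ sets. We must check that every unlisted set contains at most one element of $R$.

An element of $R$ that lies in few listed sets can be checked against all its unlisted sets by hashing. The obstacle is formed by the *heavy* elements, which lie in at least $\sqrt n$ listed sets. For these we count: we read the codegrees of the relevant pairs in $R$ and compare their sum with the contribution of the list. Three observations make this affordable.

1. After setting aside about $n^{3/2}$ sets, we can divide the elements into levels. At level $\sigma$, the set $R$ has $O(\sigma)$ elements, and every remaining set has at most about $n/\sigma$.
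2. The heavy elements are covered by about $\sqrt n$ listed sets. For each covering set and each level, it suffices to read an $(n/\sigma)\times\sigma$ submatrix of the codegree matrix.
3. These reads share most of their addresses, and a Ruzsa–Szemerédi graph lets many tests share a choice at almost no cost. We use it twice, once to choose a covering set and once to choose the subfamily from which the covering sets come.

The total cost is about $\sqrt n\cdot\sigma\cdot(n/\sigma)=n^{3/2}$.

### 1.3 Organization

Section 2 states the results we cite. Section 3 introduces verifiers, and Section 4 proves the main lemma on set systems. Sections 5 and 6 prove Theorems 1 and 2.

## 2 Preliminaries

Graphs have no loops but may have parallel edges. Two parallel edges form a cycle, and a clique has exactly one edge between any two of its vertices. We write $[t]=\{1,\dots,t\}$. In a rooted tree, every node counts as its own ancestor.

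Throughout, $n$ is a sufficiently large power of $4$, and $\lambda=\log_2 n$. We write $\widehat O(f)$ for $f\cdot2^{O(\sqrt\lambda\log\lambda)}$. In the applications, $n=\Theta(k\log k)$ with a sufficiently large constant. A word has $O(\lambda)$ bits.

**Lemma 3 ([20, 13] and [1]).** *In polynomial time, an instance of Feedback Vertex Set can be solved or reduced to an equivalent one with $O(k^2)$ vertices and edges and no larger parameter, together with a feedback vertex set $S$ of size at most $2k$.*

**Lemma 4 ([16, Sections 3.3 and 3.4]).** *In polynomial time, an instance of Cliques or Trees Vertex Deletion can be solved or reduced to an equivalent one with $O(k^2)$ vertices, edge multiplicities at most two, and no larger parameter. The reduced graph $G$ comes with a set $S$ of size at most $4k$ such that:*

- *$G-S$ consists of trees and at most $8k$ cliques on three or more vertices;*
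- *each vertex of $S$ has at most $7k$ neighbors in the trees.*

**Lemma 5 ([10, 7]; see also [15]).** *Suppose a nondeterministic random-access machine accepts a language in time $N\log^{O(1)}N$ on inputs of length $N$. In time $N^{O(1)}$ one can construct a 3-CNF formula $\varphi(x,y)$ with $N\log^{O(1)}N$ variables and clauses such that $x\in\{0,1\}^N$ is accepted if and only if $\varphi(x,y)$ holds for some $y$.*

**Lemma 6 (Behrend [2]).** *In time $t^{O(1)}$ one can find distinct positive integers $b_1,\dots,b_t\le t\cdot 2^{O(\sqrt{\log t})}$ such that $b_i+b_j=2b_l$ implies $i=j=l$.*

**Lemma 7 (Guruswami, Umans and Vadhan [11, Theorem 3.3]).** *Let $q$ be a prime power and $\nu,m,h$ positive integers. There is an explicit bipartite graph with $q^\nu$ left vertices, $q^{m+1}$ right vertices and left degree $q$ in which every set $Z$ of at most $h^m$ left vertices has at least $(q-(\nu-1)(h-1)m)|Z|$ neighbors.*

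## 3 Verifiers with Rectangle Tests

A *verifier* consists of an *advice* string and a list of $0/1$ matrices, all computed from the instance in deterministic polynomial time. It runs a fixed nondeterministic random-access program, which sees the advice but not the matrices.

The program may *test* each matrix $A$ once, by naming a set $P$ of rows and a set $Q$ of columns. The test passes if $A[P,Q]$ has no entry $1$. A run is *accepting* if the program does not reject and all its tests pass. To test a matrix several times, we include several copies.

The *cost* is the sum of the advice length, the running time, and the numbers of rows and columns of all matrices. The number of entries is not counted. A procedure *certifies* a property if it has an accepting run exactly when the property holds. Costs add when procedures are combined, and a run that exceeds a stated size bound rejects.

### 3.1 From Verifiers to Graphs

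**Lemma 8.** *From a verifier of cost $N$, one can construct in polynomial time a simple graph $H$ with $N\log^{O(1)}N$ vertices and an integer $\alpha$ with the following properties.*

1. *Independent sets of $H$ have size at most $\alpha$, and size $\alpha$ is attained if and only if there is an accepting run.*
2. *Every matrix row has its own vertex in $H$. The sets of rows selected by independent sets of size $\alpha$ are exactly the sets of rows named in accepting runs.*

*Proof.* Introduce a variable $p_a$ for each row $a$ and a variable $q_b$ for each column $b$. Apply Lemma 5 to the statement "on this advice, some non-rejecting run names exactly these rows and columns", and fix the advice bits. Call the resulting formula $\varphi$. Accepting runs correspond to assignments that satisfy $\varphi$ and the clause $\neg p_a\vee\neg q_b$ for each $1$-entry $(a,b)$.

For each variable, create two adjacent vertices representing its literals. For each clause of $\varphi$, create a clique with one vertex per literal, and join that vertex to the vertex of the opposite literal. For each $1$-entry $(a,b)$, join the positive literals $p_a$ and $q_b$.

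Let $\alpha$ be the number of variables plus the number of clauses of $\varphi$. The vertices are partitioned into $\alpha$ cliques. A choice of one literal per variable extends to an independent set meeting all these cliques exactly when it satisfies $\varphi$ and the additional clauses. ∎

### 3.2 Reading the Instance

A *table of order $r$* is a list of $r$ strings of $r$ bits. We pad smaller tables with blanks. Its matrix has a row for each string and a column for each $(j,\beta)\in[r]\times\{0,1\}$. An entry is $1$ if bit $j$ of the string differs from $\beta$.

To *read* a string, the verifier guesses a row $a$ and a string $y$, and tests $\{a\}\times\{(j,y_j):j\in[r]\}$. This passes exactly when $y$ is string $a$. Thus one string can be read at cost $O(r)$. To read many strings, we distribute them over many tables.

**Lemma 9.** *Consider $n^{O(1)}$ items and a positive integer $t\le n^{O(1)}$. Suppose each item has a nonnegative weight of at most $w$, and the total weight is at most $tw$. In polynomial time one can construct $\widehat O(t)$ sets of items, called bins, such that:*

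1. *any set of at most $t$ items can be assigned to distinct bins containing them;*
2. *every bin has weight at most $2w$;*
3. *every item lies in $\widehat O(1)$ bins.*

*Proof.* Let $h=2^{\lceil\sqrt\lambda\rceil}$. Take the least positive integers $\nu,m$ such that $h^\nu$ is at least the number of items and $h^m\ge t$. Both are $O(\sqrt\lambda)$. Let $q$ be a power of two with $\nu hm<q\le2\nu hm$, so that $q=\widehat O(1)$.

Identify the items with left vertices in Lemma 7, and take the neighborhoods of the right vertices as bins. There are $q^{m+1}\le q(2\nu m)^m ht=\widehat O(t)$ of them. The expansion factor is at least one, so Hall's theorem gives (1). The left degree gives (3).

Split each bin greedily into parts of weight at most $2w$, all but the last of weight more than $w$. This preserves (1) and (3) and adds at most $qt$ bins. ∎

A *page* of an array is one of its consecutive blocks of $\sqrt n$ words.

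**Lemma 10.** *For a fixed array of $\widehat O(n^2)$ words, a verifier can read any $\widehat O(n)$ pages at cost $\widehat O(n^{3/2})$.*

*Proof.* Apply Lemma 9 to the $\widehat O(n^{3/2})$ pages, with unit weights, $t=\widehat O(n)$ and $w=\widehat O(\sqrt n)$. Store the pages of each bin, together with their page numbers, in a table of order $\widehat O(\sqrt n)$. The verifier reads one string from each table and rejects if a page it needs is missing. By Lemma 9(1), some run obtains all the needed pages. ∎

By storing an index in the array, we can likewise read $\widehat O(n)$ records of $O(\sqrt n)$ words each.

**Lemma 11.** *Fix a set $U$ with $|U|\le n$ and an array of at most $n^2$ words, each of which names an owner in $U$. There is a procedure of cost $\widehat O(n^{3/2})$ that takes $R\subseteq U$ and at most $n$ disjoint intervals of the array. Every accepting run lists exactly the entries of these intervals whose owners are in $R$. An accepting run exists if there are at most $n$ such entries.*

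*Proof.* Guess and read at most $3n$ pages, which must include all pages containing an end of an interval. Each unread page lies inside an interval or avoids all intervals. In the incidence matrix of pages and owners, test the unread pages inside intervals against $R$. The test passes exactly when all the required entries have been read. ∎

### 3.3 Sharing a Choice among Many Tests

The next lemma stores $t^2$ matrices at roughly the cost of $t$, provided that the tested matrices share their first index.

**Lemma 12.** *Let $t\le n^{O(1)}$, and let $A_{s,j}$, for $s,j\in[t]$, be matrices with at most $r$ rows and $r$ columns. In polynomial time one can construct a matrix $A$ with $\widehat O(tr)$ rows and columns with the following property. For any $s\in[t]$ and rectangles $P_j\times Q_j$, $j\in[t]$, there is a rectangle $P\times Q$ such that*

$$A[P,Q]=0\iff A_{s,j}[P_j,Q_j]=0\ \text{ for all }j\in[t].$$

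*A verifier can compute $P$ and $Q$ in time $\widehat O(tr)$, using advice of length $\widehat O(t)$ that depends only on $t$.*

*Proof.* Take $b_1,\dots,b_t$ from Lemma 6. The matrix $A$ consists of $r\times r$ blocks. Place $A_{s,j}$ in block $(s+b_j,\ s+2b_j)$, and fill all other positions with zeros. Distinct pairs $(s,j)$ receive distinct blocks.

Let $P$ contain the rows $P_j$ of block row $s+b_j$, and let $Q$ contain the columns $Q_j$ of block column $s+2b_j$, for all $j$. Suppose the block of $A_{s',j'}$ meets $P\times Q$. Then, for some $i$ and $l$,

$$s'+b_{j'}=s+b_i,\qquad s'+2b_{j'}=s+2b_l.$$

Subtracting gives $b_i+b_{j'}=2b_l$. Hence $i=l=j'$ and $s'=s$. So $P\times Q$ meets the stored matrices in exactly the desired rectangles. ∎

The result is again a single rectangle test, so applications of the lemma can be nested.

## 4 Listing the Sets That Are Hit Twice

Let $U$ be a set with $|U|\le n$. Let $\mathcal E$ be an indexed family of subsets of $U$, with repetitions allowed, such that $|\mathcal E|\le n^2$ and $\sum_{e\in\mathcal E}|e|\le n^2$. For $R\subseteq U$, define

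$$J(R)=\{e\in\mathcal E:|e\cap R|\ge2\}.$$

This section proves our main lemma.

**Lemma 13.** *For fixed $U$ and $\mathcal E$, there is a procedure of cost $\widehat O(n^{3/2})$ that takes $R\subseteq U$ and the indices of a family $L\subseteq\mathcal E$ with $|L|\le n$, and certifies that $J(R)\subseteq L$.*

### 4.1 Partitioning Elements and Sets

We first compute levels that work for all relevant $R$ at once. Let $\Sigma=\{\sqrt n,2\sqrt n,4\sqrt n,\dots,n\}$.

**Lemma 14.** *In polynomial time one can compute $\mathcal E_0\subseteq\mathcal E$ with $|\mathcal E_0|=O(\lambda n^{3/2})$ and a level $\pi(u)\in\Sigma$ for each $u\in U$ such that, for all $\sigma\in\Sigma$:*

1. *every $e\notin\mathcal E_0$ has size at most $\sqrt n$ and contains at most $4\lambda n/\sigma$ elements of level $\sigma$;*
2. *every $R$ with $|J(R)|\le n$ contains at most $2\sigma$ elements of level at most $\sigma$.*

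*Proof.* Put all sets of size more than $\sqrt n$ into $\mathcal E_0$. There are at most $n^{3/2}$ of them. Let $\mathcal F_0$ consist of the other sets, and let $U_0=U$.

Run the following process separately for each $\sigma\in\Sigma$ with $\sigma>\sqrt n$. While $|\mathcal F_i|>n^{3/2}$, set

$$U_{i+1}=\{u\in U_i: u\text{ lies in at most }2\lambda|\mathcal F_i|/\sigma\text{ sets of }\mathcal F_i\},$$

$$\mathcal F_{i+1}=\{e\in\mathcal F_i:|e\cap U_{i+1}|>4\lambda n/\sigma\}.$$

Counting incidences between $U_{i+1}$ and $\mathcal F_i$ gives $|\mathcal F_{i+1}|\le|\mathcal F_i|/2$. So the process stops within $\lambda$ rounds. Add its last family to $\mathcal E_0$, and call its last element set $U^\sigma$. Every set outside $\mathcal E_0$ was dropped in some round, so it has at most $4\lambda n/\sigma$ elements in $U^\sigma$.

Suppose $|J(R)|\le n$. In every round,

$$\sum_{e\in\mathcal F_i}|e\cap R|\le|\mathcal F_i|+n\sqrt n\le2|\mathcal F_i|.$$

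Hence the round drops at most $\sigma/\lambda$ elements of $R$. In total, $|R\setminus U^\sigma|\le\sigma$.

Set $U^{\sqrt n}=U$, and let $\pi(u)$ be the largest $\sigma$ with $u\in U^\sigma$. Property (1) follows, using $|e|\le\sqrt n$ when $\sigma=\sqrt n$. For $\sigma<n$, the elements of level at most $\sigma$ lie outside $U^{2\sigma}$, which gives (2). For $\sigma=n$, property (2) is trivial. ∎

The levels and the indices of $\mathcal E_0$ are part of the advice. The sets in $\mathcal E_0$ are few enough to be checked individually.

**Lemma 15.** *One can certify $J(R)\cap\mathcal E_0\subseteq L$ at cost $\widehat O(n^{3/2})$.*

*Proof.* Name the elements of $U$ by $\lambda$-bit strings. For each $e\in\mathcal E_0\setminus L$, guess a name $v_e$. For each $j\in[\lambda]$ and $\beta\in\{0,1\}$, test

$$\{e\in\mathcal E_0\setminus L:\text{bit }j\text{ of }v_e\text{ is }\beta\}\times\{v\in R:\text{bit }j\text{ of }v\text{ is not }\beta\}$$

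in the incidence matrix of $\mathcal E_0$ and $U$. All tests pass exactly when $e\cap R\subseteq\{v_e\}$ for every such $e$. ∎

Let $\mathcal E_1=\mathcal E\setminus\mathcal E_0$ and $L_1=L\cap\mathcal E_1$. The verifier reads the sets of $L_1$ by Lemma 10. For each $u\in R$ it computes $L(u)=\{e\in L_1:u\in e\}$. Call $u$ *light* if $|L(u)|<\sqrt n$, and *heavy* otherwise.

A *violation at $u$* is a triple $(e,u,v)$ such that $e\in\mathcal E_1\setminus L$, the elements $u,v\in e\cap R$ are distinct, and $\pi(v)\le\pi(u)$. We have $J(R)\cap\mathcal E_1\subseteq L$ exactly when there is no violation.

### 4.2 Checking Light Elements

**Lemma 16.** *There is a procedure of cost $\widehat O(n^{3/2})$ that has an accepting run if $J(R)\subseteq L$, and has none if there is a violation at a light element.*

*Proof.* Place the sets of $\mathcal E_1$, according to their indices, at distinct leaves of a complete binary tree with $n^2$ leaves. Number its nodes $1,\dots,2n^2-1$ in breadth-first order.

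For a light element $u$, let $\mathrm{Anc}(u)$ be the set of ancestors of the leaves in $L(u)$. Then $|\mathrm{Anc}(u)|\le3\lambda\sqrt n$. Let $\mathrm{Fr}(u)$ consist of the nodes outside $\mathrm{Anc}(u)$ that are the root or have their parent in $\mathrm{Anc}(u)$. Then $|\mathrm{Fr}(u)|=O(\lambda\sqrt n)$, and every leaf outside $L(u)$ has an ancestor in $\mathrm{Fr}(u)$.

Consider the first $18\lambda^2\sqrt n$ primes, all of which are $\widehat O(\sqrt n)$. For each such prime $p$ and each residue $c$ modulo $p$, define a $U\times U$ matrix $A_{p,c}$. Its entry $(u,v)$ is $1$ if $u\ne v$ and some set of $\mathcal E_1$ containing both has an ancestor congruent to $c$ modulo $p$.

The procedure has $O(\lambda)$ rounds. It guesses a prime for each round, and assigns every pair $(u,z)$ with $u$ light and $z\in\mathrm{Fr}(u)$ to a round. In a round with prime $p$, let

$$P_c=\{u:\text{some pair }(u,z)\text{ of this round has }z\equiv c\pmod p\}.$$

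The procedure tests $P_c\times R$ in $A_{p,c}$ for all $c$. These tests share the index $p$, so by Lemma 12 the round costs $\widehat O(\sqrt n\cdot n)$.

Suppose $(e,u,v)$ is a violation with $u$ light. Then $e$ has an ancestor $z\in\mathrm{Fr}(u)$, and the round of $(u,z)$ fails at the entry $(u,v)$.

Now suppose $J(R)\subseteq L$. Call $p$ *good* for $(u,z)$ if no node of $\mathrm{Anc}(u)$ is congruent to $z$ modulo $p$. A nonzero difference of node numbers has at most $3\lambda$ prime divisors. So at most $9\lambda^2\sqrt n$ primes are not good for a given pair, which is half of those available. By averaging, some prime is good for half of any collection of pairs. Hence $O(\lambda)$ rounds suffice to give every pair a good prime.

With this choice, suppose a tested entry $(u,v)$ of $A_{p,c}$ is $1$. The set witnessing this contains two elements of $R$, so it belongs to $L(u)$. It has an ancestor congruent to $c$, and that ancestor lies in $\mathrm{Anc}(u)$. This contradicts the goodness of $p$ for the pair that put $u$ into $P_c$. ∎

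### 4.3 Checking Heavy Elements

We first cover the heavy elements by sets whose addresses have the form required by Lemma 12.

**Lemma 17.** *In polynomial time one can compute $t=\widehat O(\sqrt n)$ and families $\mathcal B_{c,j}\subseteq\mathcal E_1$ for $c,j\in[t]$, each of total size at most $2n$, with the following property. For every $R$ and $L$ with $|L|\le n$, one can choose $\widehat O(1)$ indices $c$, and at most one set from $\mathcal B_{c,j}$ for each chosen $c$ and each $j$, so that the chosen sets cover all heavy elements.*

*Proof.* Give each $e\in\mathcal E_1$ weight $|e|$. Apply Lemma 9 with the parameters $(\sqrt n,\ n^{3/2})$ in place of $(t,w)$, and call the bins *classes*. There are $t_0=\widehat O(\sqrt n)$ classes, each of weight at most $2n^{3/2}$. Each set lies in at most $D=\widehat O(1)$ classes.

Apply Lemma 9 again to each class $c$, with the parameters $(2D\sqrt n,\ n)$. Its bins are the families $\mathcal B_{c,j}$. Pad both index ranges with empty families to a common size $t$.

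Call a class *crowded* if it contains more than $2D\sqrt n$ sets of $L_1$. Since $|L_1|\le n$, at most $\sqrt n/2$ classes are crowded. If $u$ is heavy, then $\sqrt n$ sets of $L(u)$ can be assigned to distinct classes. Thus at least $\sqrt n/2$ uncrowded classes contain a set of $L(u)$. We say that these classes *serve* $u$.

In any collection of heavy elements, some uncrowded class serves a fraction of at least $\sqrt n/(2t_0)$. Choosing greedily, $O(\lambda t_0/\sqrt n)=\widehat O(1)$ uncrowded classes serve all heavy elements. In each chosen class, Lemma 9(1) assigns all its sets from $L_1$ to distinct bins. Choose these sets. ∎

**Lemma 18.** *There is a procedure of cost $\widehat O(n^{3/2})$ that has an accepting run if $J(R)\subseteq L$, and has none if there is a violation at a heavy element.*

*Proof.* Let $m(u,v)$ be the number of sets in $\mathcal E_1$ containing both $u$ and $v$. Let

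$$\mathcal P=\{(u,v)\in R\times R: u\text{ is heavy},\ v\ne u,\ \pi(v)\le\pi(u)\}.$$

The number of violations at heavy elements is

$$\sum_{(u,v)\in\mathcal P}m(u,v)\;-\;\sum_{e\in L_1}|\mathcal P\cap(e\times e)|.\tag{1}$$

The verifier computes the second sum in time $\widehat O(n^{3/2})$. For this it counts, in each $e\in L_1$ and at each level, the heavy elements and the elements of $R$. It computes $|\mathcal P|$ in the same way. It remains to read the terms of the first sum.

*The tables.* Fix $\sigma\in\Sigma$, and let $r=4\lambda n/\sigma$. The *trace* of a set consists of its elements of level $\sigma$. The traces of the sets in $\mathcal B_{c,j}$ have size at most $r$ each, by Lemma 14(1), and total size at most $2n$. Merge them greedily into at most $2n/r+1\le\sigma$ groups $g_{c,j,s}$ of size at most $2r$, so that every trace lies within one group.

Apply Lemma 9 to $U$, with unit weights and the parameters $(2\sigma,\ n/\sigma)$. This gives $\widehat O(\sigma)$ bins $V_i$, each of size at most $2n/\sigma$. Define a table $T_{c,j,s,i}$ with one string for each $v\in V_i$, listing the triples

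$$(u,\ v,\ m(u,v)),\qquad u\in g_{c,j,s}.$$

This table has order $\widehat O(n/\sigma)$. Add blank tables so that $s$ and $i$ have the same range.

*The cost of reading.* For each $(c,j)$, apply Lemma 12 to the matrices of these tables, with $s$ as the shared index. The result is one matrix $A_{c,j}$ with $\widehat O(\sigma\cdot n/\sigma)=\widehat O(n)$ rows and columns. Apply Lemma 12 again to the matrices $A_{c,j}$, with $c$ as the shared index. The result has $\widehat O(n^{3/2})$ rows and columns. One test of it performs the following *round*:

- choose one index $c$;
- for every $j$, choose one index $s_j$;
- for every $j$ and $i$, read one string of $T_{c,j,s_j,i}$.

Each round costs $\widehat O(n^{3/2})$. The verifier needs no description of the groups or bins, because the strings name their own pairs $(u,v)$.

*The procedure.* Perform $\widehat O(1)$ rounds for each level. Sort the triples obtained, and discard repetitions and those whose pairs are outside $\mathcal P$. Reject unless exactly $|\mathcal P|$ triples remain and (1) is zero. In an accepting run all triples are correct, so there is no violation at a heavy element.

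Conversely, suppose $J(R)\subseteq L$, and fix $\sigma$. By Lemma 14(2), the elements of $R$ of level at most $\sigma$ can be assigned to distinct bins $V_i$. Use one round for each index $c$ chosen in Lemma 17. Let $s_j$ name the group containing the trace of the set chosen from $\mathcal B_{c,j}$. From $T_{c,j,s_j,i}$, read the string of the element assigned to $V_i$. Make all unspecified choices arbitrarily.

Every heavy element $u$ of level $\sigma$ lies in a chosen group. So the verifier obtains $m(u,v)$ for all $v\in R$ with $\pi(v)\le\sigma$. Over all levels this covers $\mathcal P$. Since (1) is zero, the run accepts. ∎

Lemmas 15, 16 and 18 together prove Lemma 13.

## 5 Kernel for Feedback Vertex Set

We state the verification step in a form that also serves Section 6.

**Lemma 19.** *Let $G$ have $O(k^2)$ vertices and edges, and let $S$ be a given set of $O(k)$ vertices such that $G-S$ is a forest. There is a procedure of cost $\widehat O(n^{3/2})$ that takes a set $X$ of $O(k)$ vertices and certifies that $G-X$ is a forest.*

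*Proof.* Subdivide every edge inside $S$, which does not change whether $G-X$ is a forest. Let $F=G-S$ and $R=S\setminus X$. Call the edges between $S$ and $F$ *links*. A link is *active* if its end in $S$ belongs to $R$.

Root each tree of $F$, and write $F_c$ for the subtree rooted at $c$. Each vertex with children *prefers* one child with a largest subtree. A *head* is a root or a child that is not preferred. The subtree size at least doubles from a head to its parent, so each vertex has $O(\log k)$ heads among its ancestors.

*The set system.* Let $U=S\times\{1,2\}$. For each head $c$, define

$$e_c=\{(s,i)\in U:\text{at least }i\text{ links join }s\text{ to }F_c\}.$$

These sets have total size $O(k^2\log k)$. Call a head $c$ *relevant* if $F_c$ has at least two active links. Equivalently, $e_c\in J(R\times\{1,2\})$.

We claim that there are $O(k\log k)$ relevant heads if $G-X$ is a forest. Consider the relevant heads that have no other relevant head below them. Their subtrees are disjoint, and at most $|X|$ of these subtrees meet $X$. Each of the others supplies a path in $G-X$ between two vertices of $R$, which are distinct because $G-X$ has no cycle. These paths are internally disjoint and their union is acyclic, so there are at most $|R|$ of them. Every relevant head is an ancestor of one of the $O(k)$ heads just counted. This proves the claim.

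The verifier guesses a list $L$ of $O(k\log k)$ heads. By Lemma 13, it certifies that $L$ contains all relevant heads.

*The components that matter.* The top vertex of a component of $F-X$ is a vertex outside $X$ that is a root or has its parent in $X$. Let $Z$ consist of the top vertices that belong to $L$ or are preferred children of vertices of $X$. Then $|Z|=O(k\log k)$.

A top vertex outside $Z$ is a head outside $L$. Its component has at most one active link, so it meets no cycle of $G-X$. Discard these components, and contract each other component to its top vertex. This gives a bipartite multigraph $B$ on $R\cup Z$, which is a forest exactly when $G-X$ is.

*Computing $B$.* Store the links in an array, sorted by the preorder numbers of their ends in $F$. The owner of a link is its end in $S$. The links of each subtree form an interval. For each vertex of $F$, store its parent, its preferred child, and the preorder range and link interval of its subtree. By Lemma 10, the verifier can compute $Z$ and read the records of $Z\cup(X\setminus S)$.

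A vertex lies in the component of $c\in Z$ exactly when $c$ is its lowest ancestor in $Z\cup X$. By sorting the nested intervals, the verifier therefore obtains $O(k\log k)$ disjoint intervals that contain precisely the links of these components. Each interval is marked with its vertex of $Z$.

The active links in these intervals are the edges of $B$. If $B$ is a forest, there are at most $|R|+|Z|\le n$ of them. The verifier lists them by Lemma 11 and checks directly that $B$ is a forest. ∎

*Proof of Theorem 1.* Apply Lemma 3. The verifier guesses a set $X$ within the budget and applies Lemma 19. Lemma 8 gives a graph $H$ with $h=k^{3/2+o(1)}$ vertices that has an independent set of size $\alpha$ exactly when the input is a yes-instance.

Form a simple graph $H'$ by replacing each vertex of $H$ with two adjacent copies. For each edge of $H$, insert all four edges between the copies of its ends. We claim that a largest induced forest of $H'$ has twice the size of a largest independent set of $H$.

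Taking both copies of an independent set gives an induced forest. Conversely, suppose an induced forest uses both copies of the vertices in $D_2$ and exactly one copy of those in $D_1$. It has no triangle, so the vertices of $D_2$ are isolated in $H[D_1\cup D_2]$. Moreover, $H[D_1]$ is a forest and hence bipartite. Thus $H$ has an independent set of size at least $|D_2|+|D_1|/2$, which proves the claim.

The kernel is $(H',\,2(h-\alpha))$. ∎

## 6 Kernel for Cliques or Trees Vertex Deletion

### 6.1 Describing a Solution

Apply Lemma 4, and write $(G,k)$ for the reduced instance. Let $F$ be the union of the trees of $G-S$, each rooted arbitrarily, and let $K_1,\dots,K_p$ be the cliques.

Say that $s\in S$ is *attached* to $K_i$ if it has more than $k+2$ neighbors there. If a solution $X$ keeps such an $s$, then three of these neighbors survive. The component of $s$ is then a clique containing $K_i\setminus X$. Consequently, every $s\in S\setminus X$ has the following properties.

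- It is attached to at most one clique.
- If it is attached to $K_i$, then all but at most $k$ vertices of $K_i$ are joined to it by exactly one edge.
- It has at most $2k+2+2p$ neighbors in cliques to which it is not attached.

For the last property, at most $k$ of these neighbors are deleted. At most $k+2$ survive if the component of $s$ is a clique, and at most $2p$ survive if it is a tree.

The verifier will require every vertex of $S$ that fails one of these properties to be in $X$, so we remove all edges at such vertices. Call an edge between $s\in S$ and $y\notin S$ *ordinary* unless $s$ is attached to a clique containing $y$. There are $O(k^2)$ ordinary edges.

A set $X$ with $|X|\le k$ is a solution if $G-X$ has a labeling $\ell$ by nonnegative integers such that:

- **(C1)** adjacent vertices have equal labels;
- **(C2)** the vertices of label $0$ induce a forest;
- **(C3)** the vertices of each positive label induce a clique.

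Conversely, every solution has the following *canonical* labeling. Tree components get label $0$. Any other component gets label $i$ if it meets $K_i$. Each remaining component contains a vertex of $S$ and at most two vertices of $F$. These components get distinct labels in $\{p+1,\dots,p+|S|\}$.

The *default label* of a vertex is $i$ in $K_i$ and $0$ in $F$. Let $R=S\setminus X$, and let $Y$ be the set of vertices outside $S\cup X$ whose labels differ from the default. The verifier guesses $X$, $Y$ and the labels on $R\cup Y$. It checks the following conditions, all of which hold for a canonical labeling.

- **(F1)** $|Y|\le2p+2|S|$. The labels on $Y\cap F$ exceed $p$, and each occurs there at most twice.
- **(F2)** If $K_i$ meets $Y$, then $K_i\setminus X$ consists of at most two vertices, all of label $0$, and no vertex has label $i$.
- **(F3)** If $s\in R$ is attached to $K_i$, then $\ell(s)=i$. If $s\in R$ has label $i\in[p]$ and is not attached to $K_i$, then $|K_i|\le2k+2$.

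These checks need only $O(k)$ vertex records, which are read by Lemma 10.

### 6.2 Checking the Description

**Lemma 20.** *There is a procedure of cost $\widehat O(n^{3/2})$ that has an accepting run for every canonical labeling. Every labeling it accepts satisfies (C1), (C2), and (C3) for all pairs of vertices not both in $S$.*

*Proof.* We check the three conditions in turn.

*Condition (C1).* By (F2) and (F3), it holds for the edges inside each $K_i$ and for the edges from $S$ to $V(G)\setminus S$ that are not ordinary. For edges inside $S$, use the adjacency matrix of $G[S]$. For each bit of the labels, test the vertices of $R$ with value $0$ against those with value $1$.

An edge of $F$ can violate (C1) only if it has an end $y\in Y$. For each $y\in Y\cap F$, check that its degree in $F$ equals the number of its $F$-neighbors that are in $X$ or have label $\ell(y)$. The parent pointers of $(X\cup Y)\cap F$ determine this number.

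Next, list all ordinary edges between $Y$ and $R$ and check their labels. For this, apply Lemma 11 to the array of ordinary edges sorted by their ends outside $S$. A canonical labeling has $O(k)$ such edges: those of label $0$ form a forest on $Y\cup R$, and each vertex of $R$ meets at most two others.

For the remaining ordinary edges we use Lemma 13. The universe consists of a symbol $*$, the vertices of $S$, and the triples $(s,j,\beta)$, where $s\in S$, $j$ is a bit position of the labels, and $\beta\in\{0,1\}$. For $y\notin S$, let $e_y$ contain:

- the symbol $*$;
- each $(s,j,\beta)$ such that $sy$ is an ordinary edge and $\beta$ differs from bit $j$ of the default label of $y$;
- each $s$ that is attached to a clique containing $y$ but is not joined to $y$ by exactly one edge.

The total size is $O(k^2\log k)$. The chosen subset of the universe consists of $*$, the vertices $s\in R$, and the triples describing their labels. Certify that only sets $e_y$ with $y\in X\cup Y$ are hit twice. This completes (C1). It also verifies (C3) between $K_i\setminus X$ and every vertex of $R$ attached to $K_i$.

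*Condition (C2).* Let $G'$ have the vertices of $G$, the edges of $G[S]$ and $F$, and the ordinary edges. For each $i$, add a new vertex adjacent to all of $K_i$. Then $G'$ has $O(k^2)$ vertices and edges, and $G'-S$ is a forest.

Delete from $G'$ the set $X$ and the vertices of $R\cup Y$ with positive labels. By (C1), each $K_i$ disjoint from $Y$ leaves an isolated star. By (F2), the rest is the subgraph of label $0$, with some edges subdivided and some pendant vertices added. Hence Lemma 19 certifies (C2).

*Condition (C3).* For pairs involving $Y$, the edges and parent pointers already read suffice. Pairs inside $K_i$ need no check. It remains to treat the pairs $(s,i)$ such that $s\in R$ has label $i\in[p]$ and is not attached to $K_i$. We must check that $s$ is joined by exactly one edge to each vertex of $K_i\setminus X$.

If $s$ has at most $\sqrt n$ neighbors in $K_i$, read them with their multiplicities by Lemma 10. Count those outside $X$ of multiplicity one, and compare the count with $|K_i\setminus X|$.

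Call a pair $(s,i)\in S\times[p]$ *wide* if $s$ is not attached to $K_i$, has more than $\sqrt n$ neighbors there, and $|K_i|\le2k+2$. By (F3), all pairs still to be checked are wide. The instance has $O(n^{3/2})$ wide pairs, since it has $O(k^2)$ ordinary edges. Number the vertices of each clique involved by positions in $[2k+2]$.

Let $x_i$ be the least power of two greater than $|X\cap K_i|$. Then $\sum_i x_i\le2k+p$. We treat each of the $O(\lambda)$ possible values $x$ separately.

Define a family $\mathcal T_x$ of sets of positions. If $x\le\sqrt n$, take all residue classes modulo the first $x\lceil\log_2(2k+2)\rceil$ primes. Otherwise take all singletons. In both cases $|\mathcal T_x|=\widehat O(x\sqrt n)$. The complement of any set of fewer than $x$ positions is a union of members of $\mathcal T_x$, because a nonzero difference of positions has at most $\log_2(2k+2)$ prime divisors.

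Split the wide pairs of each clique into chunks of size $x\sqrt n$, allowing one smaller chunk per clique. There are $O(n/x)$ full chunks in total, and $O(n/x)$ cliques with $x_i=x$. So these cliques have $O(n/x)$ chunks. Apply Lemma 9 to all chunks, weighted by size, with $t=O(n/x)$ and $w=x\sqrt n$. Put the chunks and bins in the advice.

Each bin gets a matrix whose rows are its wide pairs and whose columns are the members of $\mathcal T_x$. The entry $((s,i),T)$ is $1$ if some vertex of $K_i$ with position in $T$ is not joined to $s$ by exactly one edge.

The verifier assigns the chunks of the cliques with $x_i=x$ to distinct bins. For a chunk of $K_i$, it tests the rows $(s,i)$ of that chunk with $s\in R$ and $\ell(s)=i$ against the members of $\mathcal T_x$ that avoid the positions of $X\cap K_i$. These tests check exactly the required pairs. Their cost is $\widehat O((n/x)\cdot x\sqrt n)=\widehat O(n^{3/2})$. ∎

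### 6.3 Constructing the Kernel

The output instance itself will check the pairs inside $S$.

*Proof of Theorem 2.* Let $R^+$ be the set of vertices of $R$ with positive labels. Extend the verifier of Lemma 20 with two checks for each label class of $R^+$. Some vertex of the class must be adjacent to all the others. If the class has at least three vertices, it must also contain a triangle. With guessed witnesses, this takes $O(k)$ reads from the adjacency matrix of $G[S]$, and canonical labelings pass.

By (C1), these classes are now exactly the components of $G[R^+]$, and none with three or more vertices is a tree. Thus (C3) holds inside $S$ exactly when every component of $G[R^+]$ is a clique or a tree. The input is therefore a yes-instance if and only if some accepting run has this property.

Add a zero matrix whose rows are indexed by $S$, and let the verifier name the rows $R^+$. Apply Lemma 8 to obtain $H$ and $\alpha$, with $h=|V(H)|=k^{3/2+o(1)}$. Double every edge of $H$. Then add a copy of $G[S]$ on the vertices representing the new rows. Output this graph with budget $h-\alpha$.

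A solution of the output must delete an end of every doubled edge. Its complement is therefore an independent set of $H$ of size exactly $\alpha$. Such a set induces a copy of $G[R^+]$ together with isolated vertices, and by Lemma 8(2) the possible sets $R^+$ are exactly those of accepting runs. Hence the output is a yes-instance if and only if the input is. ∎
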